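\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mix}{\Omega_{\mathrm{mix}}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

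\title{Causal mixing zone and global entropy solutions for the ultra-relativistic Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the ultra-relativistic Euler equations in $d\geq2$ space dimensions have a global entropy solution for every periodic initial datum of finite energy. The entropy inequality holds locally, and no smallness, symmetry or regularity is assumed. The solutions are Radon measures whose singular part, if there is one, moves at the speed of light. A Lipschitz hypersurface splits space-time into two regions. Below it all entropy solutions have the same pressure. Above it lies a mixing zone, where our solutions are locally bounded and uniqueness fails on every open set.
\end{abstract}

\section{Introduction and main results}

We consider a perfect fluid in Minkowski space, periodic in the $d\geq2$ space variables, whose pressure is $1/d$ times its proper energy density. Let $g=\mathrm{diag}(-1,1,\dots,1)$ and $q:=\frac{d+1}{d}$. A state is given by a pressure $p>0$ and a future unit timelike vector $u=(\gamma,\vec u)$. Its stress-energy tensor and its entropy current are
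\begin{equation}\label{state}
T=p\big((d+1)u\otimes u+g\big),\qquad S=p^{1/q}u .
\end{equation}
The \textbf{ultra-relativistic Euler equations} and the second law of thermodynamics read
\begin{equation}\label{Euler}
\partial_\mu T^{\mu\nu}=0,\qquad \partial_\mu S^\mu\geq0 .
\end{equation}
This is the standard model of a radiation fluid. For $d=3$ it is also the transport part of the $M_1$ system of radiative transfer \cite{Lev,DF}.

The conserved quantities are the energy and the momentum, $U=(E,m):=T^{0\,\cdot}$. The ratio $|m|/E=(d+1)v/(d+v^2)$ increases with the speed $v=|\vec u|/\gamma$. Hence $U$ determines the state, and we can write
$$T=\cT(U),\qquad S=\cS(U),\qquad \eta:=\cS^0 .$$
These maps extend continuously to the closed cone $\Gamma:=\{|m|\leq E\}$. On its boundary $\cT(U)=U\otimes U/E$ and $\cS(U)=0$. Such \textbf{light-like} states describe a beam of radiation or, for $U=0$, the vacuum. The first equation in \eqref{Euler} is a hyperbolic system of conservation laws with genuinely nonlinear acoustic fields. The second is the entropy inequality of Lax for the convex entropy $-\eta$.

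The map $\cT$ is homogeneous of degree one and $\cS$ is sublinear. Both therefore act on a $\Gamma$-valued Radon measure $U$ in the usual way:
$$\cT(U):=\cT\big(\tfrac{\dif U}{\dif E}\big)E,\qquad \cS(U):=\cS(U^{ac}),$$
where $U^{ac}$ is the density of the absolutely continuous part of $U$.

\begin{defi}
Let $U^\circ$ be a finite $\Gamma$-valued measure on $\T^d$. A $\Gamma$-valued measure $U$ on $(0,\infty)\times\T^d$, finite on bounded time intervals, is an \textbf{entropy solution} starting from $U^\circ$ if $(T,S)=(\cT(U),\cS(U))$ satisfies
\begin{subequations}\label{weak}
\begin{align}
\int\partial_\mu\psi\dif T^{\mu\nu}+\int_{\T^d}\psi(0,\cdot)\dif U^{\circ\nu}&=0,\label{weak:1}\\
\int S^\mu\partial_\mu\psi\dif x\dif t+\int_{\T^d}\psi(0,\cdot)\,\eta(U^\circ)\dif x&\leq0,\label{weak:2}
\end{align}
\end{subequations}
for every $0\leq\psi\in C_c^1([0,\infty)\times\T^d)$.
\end{defi}

This is the usual definition when $U$ is a function. There is no Young measure and no defect stress in it: the constitutive law holds exactly.

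In one space dimension, Smoller and Temple \cite{ST} obtained global entropy solutions for large $BV$ data. In several dimensions smooth solutions form shocks \cite{Chr}, $BV$ estimates fail \cite{Rau}, and approximation schemes are only known to generate measure-valued solutions in the sense of DiPerna \cite{DiP}. Existence of entropy solutions for general data is a basic open problem for multidimensional systems of conservation laws (see \cite{Daf}). We know of no result of this kind for any model of gas dynamics, relativistic or not.

The convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS09,DS10} has produced admissible solutions of the non-relativistic isentropic Euler equations for special data, such as certain Riemann data \cite{CDK}, and for dense sets of data \cite{CVY,BM}. Very recently, Demmel and Wiedemann \cite{DW} reached \emph{every} $L^2$ datum for the incompressible Euler equations. Their solutions satisfy the global inequality $\|u(t)\|_{L^2}\leq\|u(0)\|_{L^2}$, and they leave the local one open.

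Our two main theorems deal with all data and with the local inequality.

\begin{thm}\label{thm:1}
Let $d\geq2$. For every finite $\Gamma$-valued measure $U^\circ$ on $\T^d$, in particular for every $U^\circ\in L^1(\T^d;\Gamma)$, there exists a global entropy solution starting from $U^\circ$. Its singular part, if there is one, is light-like.
\end{thm}

\begin{thm}\label{thm:2}
Each such $U^\circ$ determines a mixing zone $\Mix$, which is either empty or of the form $\{t>\varphi(x)\}$ with $\varphi\geq0$ and $1$-Lipschitz, and has the following properties.
\begin{itemize}
\item[(i)] All entropy solutions starting from $U^\circ$ have the same entropy current a.e.\ outside $\Mix$. So they have the same pressure there, and the same velocity where $p>0$.
\item[(ii)] The solution in Theorem \ref{thm:1} can be chosen so that, in $\Mix$, it is a function with $p$, $1/p$ and $u$ locally bounded. Such solutions have infinitely many different restrictions to each nonempty open subset of $\Mix$.
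\end{itemize}
\end{thm}

\begin{rem}
We do not prove that the solution is a function whenever $U^\circ$ is. We do not know whether the fluid can focus into a beam of zero volume before it enters $\Mix$. Theorem \ref{thm:2} confines any such beam to $\{t\leq\varphi(x)\}$.
\end{rem}

The guiding idea comes from the work of Castro, Faraco and Mengual \cite{CFM} on the partially unstable Muskat problem. They solve the exact equation in one part of the domain and relax it only in a localized mixing zone. They join the two regimes with a partition of unity, and place the resulting error where the relaxation has room for it. For \eqref{Euler} such a localization cannot be avoided. The room needed for convex integration is a deficit of entropy, and a local inequality does not allow a deficit to be spent outside its causal future. Accordingly, we define $\Mix$ as the causal future of all the defects of all subsolutions.

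From \cite{DW} we borrow three ideas: restarting a subsolution at a time when it has a defect, taking convex combinations, and regularizing afterwards. In \cite{DW} the room is spread over the whole torus at once by a constant stress. This is not possible here, and we meet three new obstructions.

The first is algebraic. The entropy flux must be part of the differential inclusion, as the energy flux is in \cite{GK,Mar}. Oscillations that conserve it are available between states of equal pressure, whereas a convex combination mixes different pressures. We show that this costs nothing: each interior point of the full convex hull is a mixture of states with a single pressure (Lemma \ref{lemma:hull}).

The second is that a defect may be supported on a very small set, while we need room on all of its future. We convert the defect into light rays and make them collide until they fill the cone. We call the result a \emph{reserve}.

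The third is that subsolutions are only measures. We glue a subsolution to its mollification across a slab inside $\Mix$. The error is not small, even in $L^1$. However, it can be reduced to a small one by further light rays, and the reserve then absorbs it. Repeating this in slabs that approach $\partial\Mix$ gives a subsolution which is continuous in the whole zone.

\medskip
\textbf{Organization of the paper}. Section \ref{sec:sub} introduces subsolutions and proves the h-principle. We define the mixing zone in Section \ref{sec:zone}, build the reserve in Section \ref{sec:reserve} and regularize in Section \ref{sec:reg}. Section \ref{sec:proof} contains the proof of the theorems and an extension to $\R^d$.

\medskip
\textbf{Notation}.
\begin{itemize}
\item (Geometry) Points are $X=(t,x)$, and $e_0,\dots,e_d$ is the standard basis. We write $\langle\cdot,\cdot\rangle$ for the Minkowski product, $|v|_g:=\sqrt{-\langle v,v\rangle}$, and $|\cdot|$ for the Euclidean norm. Timelike, null and causal vectors are future-directed. $I^\pm(X)$ are the open future and past cones of $X$. Local constructions are done in $\R^{1+d}$ and projected to the torus.
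\item (Tensors) $\tr T:=g_{\mu\nu}T^{\mu\nu}$, $\dv$ is the space-time divergence, and $T\geq0$ means positive semidefinite. We fix the $2d$ null vectors $\ell_j=e_0\pm e_i$ and set
$$T_*:=\sum_j\ell_j\otimes\ell_j=\mathrm{diag}(2d,2,\dots,2).$$
\item (Measures) $\|\cdot\|$ is the total variation. Functions are identified with absolutely continuous measures.
\end{itemize}

\section{The subsolution and the h-principle}\label{sec:sub}

\subsection{The convex hull}

We will use a decomposition due to Sturm and Zhang \cite{SZ}: every symmetric $R\geq0$ can be written as
\begin{equation}\label{SZ}
R=\frac1{d+1}\sum_{i=0}^{d}w_i\otimes w_i,\qquad\langle w_i,w_i\rangle=\tr R,
\end{equation}
with $w_i$ Borel functions of $R$. To see it, start from the columns of $((d+1)R)^{1/2}$. If one has square above $\tr R$ and another below, rotate this pair until one of them has square $\tr R$, and repeat. In particular,
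$$\cD:=\{T\geq0,\ \tr T=0\}$$
is the convex cone generated by the tensors $\ell\otimes\ell$ with $\ell$ null.

Let $K$ be the set of states \eqref{state}, $K_p$ the subset with pressure $p$, and $\cC$ the closed convex hull of $K$. On $\cC$ we have $T\in\cD$, $S$ is causal, and
\begin{equation}\label{bounds}
|T|+|S|^q\leq CE .
\end{equation}
The closure $\overline K$ contains all the pairs $(\ell\otimes\ell,0)$. Hence the recession cone of $\cC$ is $\cD\times\{0\}$, and
\begin{equation}\label{add}
\cC+\cD\times\{0\}=\cC .
\end{equation}

For a timelike vector $b$, let $z_b\in K$ be the state with $u=b/|b|_g$ and $p=|b|_g^{-d-1}$. The relative entropy current is
$$\cH_b^\mu(T,S):=-T^{\mu\nu}g_{\nu\lambda}b^\lambda+|b|_g^{-d-1}b^\mu-(d+1)S^\mu .$$

\begin{lemma}\label{lemma:H}
On $\cC$ the vector $\cH_b$ is causal, and $\cH_b^0$ vanishes only at $z_b$. Consequently, for timelike $U$,
\begin{equation}\label{eta}
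(d+1)\eta(U)=\min_b\big(-\langle b,U\rangle+|b|_g^{-d-1}b^0\big),
\end{equation}
and $\eta$ is concave and nondecreasing along $\Gamma$. Every $(T,S)\in\cC$ satisfies $S^0\leq\eta(U)$. If equality holds, or if $U$ is light-like, then $(T,S)=(\cT(U),\cS(U))$.
\end{lemma}
\begin{proof}
By Lorentz and scaling invariance we may take $b=e_0$ to check causality. For a state in $K$ put $y=p^{-1/(d+1)}$ and $k=\gamma\pm|\vec u|$. The spatial part of $\cH_b$ is $(d+1)p(\gamma-y)\vec u$. Since $2\gamma k=k^2+1$,
$$\cH_b^0\pm(d+1)p(\gamma-y)|\vec u|=p\Big(\tfrac{d+1}2(k-y)^2+y^{d+1}+\tfrac{d-1}2-\tfrac{d+1}2y^2\Big).$$
By the arithmetic-geometric mean inequality this is positive unless $k=y=1$. For a light-like state, $\cH_b=U+e_0$. So $\cH_b$ is timelike on $\overline K\setminus\{z_b\}$ and zero at $z_b$. Being affine, it is causal on $\cC$.

Now let $b$ be arbitrary. By \eqref{bounds}, $\cH_b^0$ grows linearly at infinity. Hence for each $\ep>0$ there is $C_\ep$ with $|z-z_b|\leq\ep+C_\ep\cH^0_b(z)$ on $\overline K$. This inequality is convex, so it holds on $\cC$. Thus $\cH_b^0$ vanishes only at $z_b$.

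The statements for timelike $U$ follow by choosing $b$ with $z_b=(\cT(U),\cS(U))$. If $U$ is light-like, the null vectors in a decomposition of $T\in\cD$ are all parallel to $U$, so $T=\cT(U)$. Moreover $S^0\leq\eta(U)=0$, by applying the timelike case to $(T+\ep T_*,S)$ and letting $\ep\to0$.
\end{proof}

Interiors below are taken in the linear space $\{\tr T=0\}$.

\begin{lemma}\label{lemma:hull}
Let $(T,S)\in\cC$ with $S$ timelike, and let $c>0$. Then $(T+cT_*,S)$ lies in the interior of $\conv K_p$ for some $p>0$.
\end{lemma}
\begin{proof}
Put $a=\frac{d-1}{d+1}\in(0,1)$ and
$$R_p(T,S):=T-pg-(d+1)p^{-a}S\otimes S,$$
which vanishes on $K_p$.

\textit{Step 1. There is $0<p\leq|S|_g^q$ with $R_p(T,S)\geq0$.} The inequality $R_p^{00}\geq0$ bounds $p$ from below. Hence, by approximation, we may assume that $(T,S)=\Av(T',S')$ is a finite average of states in $K$. Denote their pressures by $p'$ and their velocities by $(\gamma,\vec u)$, and let $\bar p=\Av p'$. For every covector $\xi$,
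$$(S\cdot\xi)^2\leq\Av[p'^{\,a}]\;\Av[p'^{-a}(S'\cdot\xi)^2]\leq\bar p^{\,a}\,\Av[p'^{-a}(S'\cdot\xi)^2].$$
So $R_{\bar p}(T,S)\geq0$, and we are done if $\bar p\leq|S|_g^q$.

Otherwise we normalize $S=e_0$, so that $\ep:=\bar p-1>0$, and show that $R_1\geq0$. Let $n=p'^{\,1/q}$. Then $\Av[n\gamma]=1$ and $\Av[n\vec u]=0$. Set
$$W=(d+1)\Av[p'\,\vec u\otimes\vec u],\qquad w=\sum_iW^{ii},\qquad B=(d+1)\Av[(p'\gamma-n)\vec u].$$
Then
$$R_1=\begin{pmatrix}d\ep+w&B^{\mathsf T}\\ B&\ep I+W\end{pmatrix}.$$
By Jensen's inequality and $\Av n\leq1$, we have $\Av[n^2/p']=\Av[n^{(d-1)/d}]\leq1$. Therefore
$$(d+1)\Av\Big[\frac{(p'\gamma-n)^2}{p'}\Big]=(d+1)\big(\bar p-2+\Av[n^2/p']\big)+w\leq(d+1)\ep+w .$$
For $\xi\in\R^d$, the Cauchy--Schwarz inequality and $W(\xi,\xi)\leq w|\xi|^2$ give
$$(B\cdot\xi)^2\leq\big((d+1)\ep+w\big)W(\xi,\xi)\leq(d\ep+w)\big(\ep|\xi|^2+W(\xi,\xi)\big).$$
This says that $R_1\geq0$.

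\textit{Step 2. Conclusion.} After adding $cT_*$ to $T$ and decreasing $p$ slightly, we have $R_p>0$ and $p<|S|_g^q$. These conditions are open, so it suffices to show that they imply membership in $\conv K_p$.

Let $\bar u=p^{-1/q}S$ and $R=R_p/((d+1)p)$. Then $\tr R=|\bar u|_g^2-1>0$. Decompose $R$ as in \eqref{SZ}. The spacelike line $\bar u+sw_i$ meets the upper unit hyperboloid at two values $s_\pm$, with
$$s_+s_-=\frac{1-|\bar u|_g^2}{\langle w_i,w_i\rangle}=-1 .$$
So the probability measure on these two points with mean $\bar u$ has second moment $\bar u\otimes\bar u+w_i\otimes w_i$. Averaging over $i$ represents our point as a mixture of states in $K_p$.
\end{proof}

\subsection{Subsolutions}

Let $z=(T,S)$, where $T$ is a measure and $S$ a locally integrable function. We call $z$ \textbf{$\cC$-valued} if $(T^{ac},S)\in\cC$ a.e.\ and the singular part of $T$ is $\cD$-valued. Equivalently, the average of $z$ against every continuous, compactly supported probability density lies in $\cC$. This property is preserved by convex combinations, mollification and weak limits.

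\begin{defi}
A \textbf{subsolution} is a $\cC$-valued pair on $(0,\infty)\times\T^d$ which satisfies \eqref{weak}. We denote the set of subsolutions starting from $U^\circ$ by $\Sub(U^\circ)$.
\end{defi}

Entropy solutions are subsolutions. Conservation of energy and \eqref{bounds} give $T=T_t\dif t$ with $\|T_t\|\leq C$, and a uniform bound for $S$ in $L^\infty_tL^q_x$. Hence $\Sub(U^\circ)$ is convex and weakly compact.

\begin{proposition}\label{prop:exist}
$\Sub(U^\circ)$ is not empty.
\end{proposition}
\begin{proof}
We use the Lax--Friedrichs scheme with time step $h/d$. Let $U_0$ be a mollification of $U^\circ$ at scale $h$, plus $he_0$, and define
$$U_{n+1}(x):=\frac1{2d}\sum_{i,\pm}(\cT^{0\,\cdot}\pm\cT^{i\,\cdot})(U_n(x\mp he_i)).$$
If $T=\sum\ell\otimes\ell$ is positive definite, then $T^{0\,\cdot}\pm T^{i\,\cdot}=\sum(\ell^0\pm\ell^i)\ell$ is timelike. So all the $U_n$ are timelike. Let $b$ be the minimizer in \eqref{eta} for $U_{n+1}(x)$. Summing the inequalities $\cH_b^0\pm\cH_b^i\geq0$ at the points $x\mp he_i$ gives
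$$\eta(U_{n+1}(x))\geq\frac1{2d}\sum_{i,\pm}(\cS^0\pm\cS^i)(U_n(x\mp he_i)).$$
Also, $\eta(U_0)$ dominates the mollification of $\eta(U^\circ)$, by concavity and monotonicity.

The pairs $(\cT(U_n),\cS(U_n))$, extended as step functions of time, are $K$-valued and bounded in $L^\infty_t(L^1_x\times L^q_x)$. Summation by parts shows that they satisfy \eqref{weak} up to an error $o(1)$ for each smooth $\psi$. Any weak limit as $h\to0$ is a subsolution.
\end{proof}

\subsection{The h-principle}

\begin{thm}\label{thm:hp}
Let $z=(T,S)\in\Sub(U^\circ)$ be continuous on an open set $\Omega$. Assume that at each point of $\Omega$, $S$ is timelike and $z-(cT_*,0)\in\cC$ for some $c>0$. Then there are elements of $\Sub(U^\circ)$ which equal $z$ outside $\Omega$ and, in $\Omega$, are $K$-valued functions with $p,1/p,u$ locally bounded. They have infinitely many different restrictions to each nonempty open subset of $\Omega$.
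\end{thm}
\begin{proof}
We follow the Baire category scheme of \cite{DS09}. By Lemma \ref{lemma:hull} and continuity, $\Omega$ is a locally finite union of closed cubes $Q$ with disjoint interiors, such that $z(Q)$ lies in the interior of $\conv K_Q$ for a compact subset $K_Q$ of some $K_p$. One of the cubes may be taken inside any given open set.

\textit{Step 1. Localized waves.} Take two different states in $K_p$, with velocities $u$ and $u'$. Let $a=u-u'$ and $b=(u+u')/|u+u'|_g$, so that $\langle a,b\rangle=0$. The difference of the two states has the form $\big(\alpha(a\otimes b+b\otimes a),\beta a\big)$. Since $d\geq2$, there is a unit spacelike vector $c$ orthogonal to $a$ and $b$. With $\partial_a=a^\mu\partial_\mu$, consider the vector-valued operators
$$V_1=b\,\partial_c-c\,\partial_b,\qquad V_2=(c\,\partial_c-b\,\partial_b)\partial_a-a(\partial_c^2-\partial_b^2).$$
They satisfy $\dv V_1=\dv V_2=\langle V_1,V_2\rangle=0$. So for any smooth $\psi$ the pair
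$$\big(\alpha(V_1\otimes V_2+V_2\otimes V_1)\psi,\ \beta\,\partial_cV_2\psi\big)$$
is divergence-free, with symmetric and traceless first component. For $\psi=N^{-3}\zeta(X)\sin(N\langle c,X\rangle)$ it equals $\zeta\cos(N\langle c,X\rangle)$ times the difference of the two states, up to $O(1/N)$.

\textit{Step 2. Perturbation.} Let $\mathcal X_0$ be the set of divergence-free pairs $w\in C_c^\infty(\mathrm{int}\,Q)$ such that $z+w$ takes values in the interior of $\conv K_Q$. Write a point $\bar z$ of this interior as $\sum\lambda_iz_i$, with a bounded number of $z_i\in K_Q$ and with $\lambda_1$ the largest weight. For some $i$ we have $\lambda_i|z_i-z_1|\gtrsim\dist(\bar z,K_Q)$, and the segment with endpoints $\bar z\pm\frac12\lambda_i(z_i-z_1)$ lies in the interior too. We place the waves of Step 1 in many small disjoint balls. This shows that each $w\in\mathcal X_0$ is a weak limit of elements $w'\in\mathcal X_0$ with
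$$\|w'-w\|_{L^2}\gtrsim\|\dist(z+w,K_Q)\|_{L^2(Q)} .$$

\textit{Step 3. Conclusion.} The weak $L^2$ closure $\mathcal X$ of $\mathcal X_0$ is a compact metrizable space. The inclusion of $\mathcal X$ into $L^2$, with the norm topology, is a pointwise limit of continuous maps (mollifications). So its points of continuity are dense. By Step 2, $z+w\in K_Q$ a.e.\ at each of them. There are infinitely many, since $0\in\mathcal X$ is not one of them.

Choose one such $w_Q$ in each cube. It has zero mean, so \eqref{bounds} gives $\|w_Q\|_{L^1}\leq C\int_Q(E+S^0)$. Hence $\sum_Qw_Q$ converges in $L^1$ on bounded time intervals. Adding it to $z$ does not change the left-hand sides of \eqref{weak}.
\end{proof}

\section{The mixing zone}\label{sec:zone}

From now on $U^\circ$ is fixed. Given a subsolution $z$, let $N$ be a Lebesgue-null Borel set carrying the singular part of $T$. Define
$$A_\ep:=\Big\{\big|\tfrac{\dif m}{\dif E}\big|\leq1-\ep\Big\}\cap\Big(N\cup\big\{S^0\leq\eta((1-\ep)U^{ac})\big\}\Big),\qquad A:=\bigcup_{\ep>0}A_\ep .$$
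Lemma \ref{lemma:H} shows that $z$ is \textbf{exact} on every Borel set $B$ with $E(A\cap B)=0$. By this we mean that, on $B$, $(T,S)=(\cT(U),\cS(U))$ and the singular part of $U$ is light-like.

\begin{defi}
A \textbf{defect point} is a point of $(0,\infty)\times\T^d$ in the support of $E|_A$, for some $z\in\Sub(U^\circ)$. The \textbf{mixing zone} is
$$\Mix:=\bigcup\{I^+(P)\,:\,P\text{ is a defect point}\}.$$
\end{defi}

If it is not empty, $\Mix=\{t>\varphi(x)\}$ with $\varphi(x)=\inf_P(t_P+\dist(x,x_P))$. This function is nonnegative and $1$-Lipschitz. We write $\Omega^\delta:=\{t>\varphi(x)+\delta\}$.

\begin{lemma}\label{lemma:thin}
For any subsolution, $U$ is light-like $E$-a.e.\ on every $1$-Lipschitz graph $\{t=\phi(x)\}$ and on every $1$-Lipschitz curve $\{x=\xi(t)\}$.
\end{lemma}
\begin{proof}
Let $0\leq\zeta\in C_c^\infty(0,\infty)$. For the graph, take a smooth $\phi_\delta$ with $|\nabla\phi_\delta|\leq1$ and $|\phi_\delta-\phi|\leq\delta$. Take also a bounded increasing $h\in C^\infty(\R)$ with $h'\geq1$ on $[-1,1]$. We test the energy equation with $\zeta(t)\,\delta\,h((t-\phi_\delta)/\delta)$. Since $E-m\cdot\nabla\phi_\delta\geq E-|m|\geq0$,
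$$\int_{\{t=\phi\}}\zeta\dif(E-|m|)\leq C\delta .$$
Letting $\delta\to0$ proves the first claim.

For the curve, we test the momentum equations with $\zeta(t)(x-\xi(t))\vartheta((x-\xi(t))/\delta)$, where $\vartheta$ is a cut-off equal to $1$ near the origin. Lipschitz regularity in $t$ suffices, because $T=T_t\dif t$. The terms supported in $\{0<|x-\xi(t)|\leq C\delta\}$ vanish as $\delta\to0$. Using $\sum_iT^{ii}=E$ we obtain
$$\int_{\{x=\xi\}}\zeta\dif(E-m\cdot\xi')=0 .$$
As $|\xi'|\leq1$, this gives $|m|=E$ on the curve.
\end{proof}

\begin{proposition}\label{prop:outside}
Every subsolution is exact outside $\Mix$.
\end{proposition}
\begin{proof}
Defect points lie in the closure of $\Mix$. The graph of $\varphi$ carries no mass of $E|_A$, by Lemma \ref{lemma:thin}. Hence $E|_A$ is carried by $\Mix$.
\end{proof}

\section{The reserve}\label{sec:reserve}

In this section and the next we assume that $\Mix\neq\emptyset$.

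\begin{defi}
Let $\omega:(0,\infty)\to(0,\infty)$ be continuous, nondecreasing and bounded. A subsolution $z$ has \textbf{reserve} $\omega$ if $z-(\omega(t-\varphi(x))T_*,0)$ is $\cC$-valued on $\Mix$.
\end{defi}

\begin{thm}\label{thm:reserve}
Some element of $\Sub(U^\circ)$ has a reserve.
\end{thm}

Our building blocks are \textbf{light rays}, the null analogue of the bars of a Michell truss \cite{BGS}. If $\ell$ is null, then $\ell\otimes\ell\int_0^{s_0}\delta_{X+s\ell}\dif s$ is a $\cD$-valued measure, and
\begin{equation}\label{ray}
\dv\Big(\ell\otimes\ell\int_0^{s_0}\delta_{X+s\ell}\dif s\Big)=\ell\,(\delta_X-\delta_{X+s_0\ell}).
\end{equation}
Thus the ray takes up the momentum $\ell$ at $X$ and delivers it at its endpoint, which may be at infinity. By \eqref{add}, rays can be added freely to a $\cC$-valued pair.

We will use two elementary facts. Two non-parallel rays arriving at a point deliver a timelike momentum. From a timelike momentum one can emit any finite family of sufficiently weak rays, and what is left is the sum of two null vectors, which we send to infinity.

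\begin{lemma}\label{lemma:seed}
For each $Q\in\Mix$ there are a ball $B_Q$ centred at $Q$, a constant $c_Q>0$ and $z_Q\in\Sub(U^\circ)$ such that
$$z_Q-\Big(c_Q\sum_j\mathbf 1_{B_Q+\R_+\ell_j}\,\ell_j\otimes\ell_j,\ 0\Big)$$
is $\cC$-valued.
\end{lemma}
\begin{proof}
Let $Q\in I^+(P)$, where $P$ is a defect point of a subsolution $z$. Let $B$ be a ball centred at $P$ with small radius $r$, and fix $\ep$ with $E(A_\ep\cap B)>0$.

\textit{Step 1. Two sources.} For a.e.\ time $a$, the slice $(T_a,S(a))$ is $\cC$-valued, and $z$ satisfies \eqref{weak} on $(0,a)$ with final values $U_a$ and $S^0(a)$. For these times let $\nu_a$ be the restriction of $E_a$ to $A_\ep\cap B$. Consider the points $(a,x)$ with $x\in\mathrm{supp}\,\nu_a$. If no two of them were spacelike separated, they would lie on a $1$-Lipschitz curve, contradicting Lemma \ref{lemma:thin}. So two of them, $P_1$ and $P_2$, at times $a_1$ and $a_2$, are spacelike separated. Let $N_i$ be a small closed neighbourhood of $P_i$ in the slice $\{t=a_i\}$, so that $N_1$ and $N_2$ are still spacelike separated.

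We stop $z$ at time $a_i$ and continue it, by Proposition \ref{prop:exist}, from the datum
$$\widetilde U_i=U_{a_i}-\ep\,U_{a_i}|_{A_\ep\cap B\cap N_i}.$$
The definition of $A_\ep$ gives $\eta(\widetilde U_i)\geq S^0(a_i)$, so the entropy inequality is preserved. Let $\tilde z$ be the average of the two pairs obtained in this way. It satisfies all the conditions of a subsolution, except that
$$\dv\widetilde T=-w_1\nu_1-w_2\nu_2 .$$
Here $\nu_i$ is a probability measure on $N_i$, and $w_i$ takes values in a compact set of timelike vectors. We will carry this momentum away with light rays.

\textit{Step 2. Collisions.} Fix $X_i\in N_i$. The future light cones of $X_1$ and $X_2$ meet along a spacelike hyperboloid. It contains the point $Y_0$ at which two signals sent from $X_1$ and $X_2$ towards each other meet, and $|Y_0-P|\leq Cr$. For $r$ and $B_Q$ small, $Y_0$ lies in a fixed compact subset of $I^-(Q')$ for all $Q'\in2B_Q$.

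Since $d\geq2$, the hyperboloid contains a hyperbola through $Y_0$ along which $t\to\infty$ in both directions. It leaves $I^-(Q')$ at two first exit points $Y_+$ and $Y_-$. These are spacelike separated, so the null vectors $Q'-Y_\pm$ are nonzero and not parallel. For the same reason, $Y_\pm-X_1$ and $Y_\pm-X_2$ are not parallel.

Starting from the momenta $w_i(X_i)$, we send weak rays from $X_1$ and $X_2$ to both $Y_+$ and $Y_-$. Each of these points receives a timelike momentum, from which we send a weak ray to $Q'$. Then $Q'$ receives a timelike momentum too, and from it we emit infinite rays with momenta $c\ell_j$, for all $j$. At each of the five vertices the remainder goes to infinity.

The resulting network has divergence $w_1(X_1)\delta_{X_1}+w_2(X_2)\delta_{X_2}$, and can be chosen Borel in $(X_1,X_2,Q')$. The points $Y_\pm$ remain in a compact set and at a positive distance from $Y_0$. So all the angles involved are bounded below, and $c>0$ can be chosen uniformly.

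\textit{Step 3. Averaging.} Average the network with respect to $\nu_1\otimes\nu_2$ and to normalized Lebesgue measure on $2B_Q$, and add the result to $\widetilde T$. This gives a subsolution $z_Q$. The rays leaving the points $Q'$ in direction $\ell_j$ have a density which is bounded below on $B_Q+\R_+\ell_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reserve}]
Cover $\Mix$ by countably many balls $B_{Q_k}$ and set $z=\sum_{k\geq1}2^{-k}z_{Q_k}$. Finitely many of the balls cover the compact graph $\{t=\varphi+\delta\}$. Every backward ray in direction $\ell_j$ from a point of $\Omega^\delta$ meets this graph. Hence $z-(c(\delta)T_*,0)$ is $\cC$-valued on $\Omega^\delta$ for some $c(\delta)>0$, which we may take nondecreasing in $\delta$. Any admissible $\omega$ with $\omega(s)\leq c(s/2)$ is a reserve.
\end{proof}

\section{Regularization}\label{sec:reg}

\begin{thm}\label{thm:reg}
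Some element of $\Sub(U^\circ)$ has a reserve, is continuous on $\Mix$, and has $S$ timelike at every point of $\Mix$.
\end{thm}

We obtain this by iterating the next proposition. Fix a smooth probability density $k$ with compact support in $I^+(0)\cap B_1$, and let $k_\sigma=\sigma^{-d-1}k(\cdot/\sigma)$.

\begin{proposition}\label{prop:step}
Let $z=(T,S)$ be a subsolution with reserve $\omega$, and let $\delta,\ep_0>0$ be small. There are $0<\ep,\sigma\leq\ep_0$ and a subsolution $z'=(T',S')$ with reserve $(1-\ep_0)\omega$ such that, on $\Omega^{8\delta}$, $z'$ is continuous, $S'$ is timelike and
$$|T'-T*k_\sigma|+|S'-(1-\ep)S*k_\sigma|\leq\ep_0 .$$
\end{proposition}

Choose a smooth $\tilde\varphi$ with $|\nabla\tilde\varphi|\leq1$ and $|\tilde\varphi-\varphi|\leq\delta/2$. Let $h$ be smooth and nondecreasing, with $h=0$ on $(-\infty,0]$ and $h=1$ on $[1,\infty)$. We declare
$$\theta:=\ep\,h\Big(\frac{t-\tilde\varphi}\delta-3\Big),\qquad\chi:=h\Big(\frac{t-\tilde\varphi}\delta-5\Big),$$
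and glue $z$ to its mollification:
$$z^\sigma=(T^\sigma,S^\sigma):=(1-\chi)z+\chi\,z*k_\sigma .$$
Both cut-offs are nondecreasing along causal directions, and their gradients are supported in the compact slab $\cZ:=\{3\delta\leq t-\tilde\varphi\leq6\delta\}$. Let $\rho:=\delta/10$. The $5\rho$-neighbourhood of $\cZ$ is contained in $\Omega^\delta\setminus\Omega^{8\delta}$. In the rest of the section, constants $C$ may depend on $z$ and $\delta$, but not on $\ep$ or $\sigma$.

\subsection{Absorbing a force}

A force of small total variation costs only a small and bounded part of the reserve.

\begin{lemma}\label{lemma:force}
Let $F$ be a vector measure supported in the $3\rho$-neighbourhood of $\cZ$. There is a symmetric tensor measure $\Sigma$, supported in $\Omega^\delta$, such that $\dv\Sigma=F$ and $\Sigma+C\|F\|T_*$ is $\cD$-valued. On $\Omega^{8\delta}$ it is smooth, with $|\Sigma|\leq C\|F\|$.
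\end{lemma}
\begin{proof}
Let $\ell$ be null and $\mu\geq0$. Average the rays from $X$ to $X+s\ell$ with respect to $\mu(\mathrm dX)$ and to a smooth probability density in $s>0$ supported near $0$. By \eqref{ray} we get a $\cD$-valued measure with divergence $\ell\mu-\ell\mu'$, where $\mu'$ is a smooth convolution of $\mu$ along $\ell$. Rays from $X-s\ell$ to $X$ do the same for the force $-\ell\mu$.

For $d\geq2$ the null cone is not covered by finitely many hyperplanes. So we can choose $(d+1)^2$ null vectors such that any $d+1$ of them are independent. Group them into $d+1$ bases. Expand $F$ in the first basis, split the coefficients into positive and negative parts, and apply the above to each term. Expand each resulting term in the second basis, and continue. In the end every term has been convolved along $d+1$ independent directions.

We obtain a $\cD$-valued $\Sigma'$ and a smooth $\widetilde F$, both supported in the $4\rho$-neighbourhood of $\cZ$, with
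$$\dv\Sigma'=F-\widetilde F,\qquad\|\widetilde F\|_{L^\infty}\leq C\|F\| .$$
Write $\widetilde F=\sum_j\widetilde F_j\ell_j$ and solve $\partial_{\ell_j}f_j=\widetilde F_j$ with $f_j=0$ in the past. Each $f_j$ is smooth and supported in $\Omega^\delta$, and $|f_j|\leq C\|F\|$. We take $\Sigma=\Sigma'+\sum_jf_j\,\ell_j\otimes\ell_j$.
\end{proof}

\subsection{The stress-energy tensor}

If $T$ has a singular part, $\|\dv T^\sigma\|$ need not tend to zero with $\sigma$. We repair this with rays that bend slightly. The proof uses the fact that a divergence-free measure is almost invariant along the range of its density, which is familiar from the theory of currents (cf.~\cite{AM}).

\begin{lemma}\label{lemma:T}
Given $\ep>0$, for all small $\sigma$ there is a $\cD$-valued measure $\Sigma_1$, supported in the $\rho$-neighbourhood of $\cZ$, with $\|\dv(T^\sigma+\Sigma_1)\|\leq\ep$.
\end{lemma}
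\begin{proof}
Let $M=\dif T/\dif E$. By \eqref{SZ}, $M=\sum_{i=0}^dv_i\otimes v_i$ with bounded Borel fields $v_i$, which are null or zero and belong to the range of $M$. Put $\mu_i=(\partial_{v_i}\chi)E\geq0$. Since $\nabla\chi$ is Lipschitz,
$$\dv T^\sigma=(T*k_\sigma-T)\nabla\chi=\sum_i\big((v_i\mu_i)*k_\sigma-v_i\mu_i\big)+O(\sigma)$$
in total variation. We treat each $i$ separately and drop the index.

\textit{Step 1. Bent rays.} Fix a large $L$. Given $X$ and $Y\in\mathrm{supp}\,k$, the vector $w=v(X)+Y/L$ is timelike and $|w|_g\leq CL^{-1/2}$. Let $e$ be a spatial unit vector orthogonal to the spatial part of $w$, chosen in a Borel way. Then $\ell_\pm=w\pm|w|_ge$ are null, and $|\ell_\pm-v(X)|\leq CL^{-1/2}$.

Starting at $X$, follow a ray with momentum $\ell_+$ and then one with momentum $\ell_-$, each for a parameter length $\sigma L/2$. The path ends at $X+\sigma Lv(X)+\sigma Y$. Let $\Sigma_1$ be the integral of these paths against $k(Y)\dif Y\,\mu(\mathrm dX)$. By \eqref{ray},
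$$\dv\Sigma_1=v\mu-\int v(X)\,k_\sigma\big(\cdot-X-\sigma Lv(X)\big)\dif\mu(X)+O(L^{-1/2})$$
in total variation. It remains to show that, for fixed $L$, the shift $\sigma Lv(X)$ changes the integral by $o(1)$ in $L^1$ as $\sigma\to0$.

\textit{Step 2. Removing the shift.} Each component of the change has the form
\begin{equation}\label{shift}
\sigma L\int_0^1\!\!\int f(X)\,v(X)\cdot\nabla k_\sigma\big(\cdot-X-s\sigma Lv(X)\big)\dif E(X)\dif s,
\end{equation}
with $f$ bounded and supported in $\cZ$. Since $v$ lies in the range of $M$, the field $fv$ can be approximated in $L^1(E)$ by fields $Ma$, with $a$ a smooth compactly supported covector. We also approximate $v$ in $L^1(E)$, near $\cZ$, by a smooth field $\tilde v$.

We have $\|\nabla^jk_\sigma\|_{L^1}\leq C\sigma^{-j}$. So replacing $v$ by $\tilde v$ in the argument of $\nabla k_\sigma$, and then $fv$ by $Ma$, changes \eqref{shift} in $L^1$ by an arbitrarily small amount, uniformly in $\sigma$.

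After the replacement the inner integral is taken against the vector measure $Ta$. Its divergence $T:\nabla a$ is a finite measure. Moreover,
$$\nabla_X\big[k_\sigma(\cdot-X-s\sigma L\tilde v(X))\big]=-(I+O(\sigma))\,(\nabla k_\sigma)(\cdot-X-s\sigma L\tilde v(X)).$$
An integration by parts shows that the inner integral is bounded in $L^1$ as $\sigma\to0$. The factor $\sigma L$ in \eqref{shift} then gives the claim.

To finish, choose first $L$ large and then $\sigma$ small.
\end{proof}

\subsection{The entropy current}

Gluing also creates sinks of entropy. We cancel them with a current $J$, which carries the missing entropy into the future. The factor $1-\theta$ below makes room for $J$ in a convex combination.

\begin{lemma}\label{lemma:S}
Given $\ep>0$, for all small $\sigma$ there are a vector field $J\in L^q_{\mathrm{loc}}$ and a $\cD$-valued $\Sigma_2\in L^1$, the latter supported in the $3\rho$-neighbourhood of $\cZ$, such that:
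\begin{itemize}
\item[(a)] $\dv\big((1-\theta)S^\sigma+J\big)\geq0$ and $\|\dv\Sigma_2\|\leq C\ep$;
\item[(b)] $J=0$ on $\{\theta=0\}$, and $\theta^{-1}(\Sigma_2+C\ep T_*,J)\in\cC$ a.e.\ on $\{\theta>0\}$;
\item[(c)] on $\Omega^{8\delta}$, $J$ is continuous and timelike, and $|J|\leq C\ep$.
\end{itemize}
\end{lemma}
\begin{proof}
\textit{Step 1. The current.} Let $r=\nabla\chi\cdot(S*k_\sigma-S)$. Since $S\in L^q_{\mathrm{loc}}$, we have $\|r\|_{L^q}\leq\ep$ for small $\sigma$. Also $\dv S^\sigma\geq r$, and $S^\sigma=S$ where $\nabla\theta\neq0$. Hence $\dv((1-\theta)S^\sigma)\geq-f$, where
$$f:=|r|+\nabla\theta\cdot S+\partial_t\theta\geq0 .$$
This function is supported in $\cZ$, vanishes on $\{\theta=0\}$, and satisfies $\|f\|_{L^1}\leq C\ep$.

Let $\kappa$ be a smooth probability density on $\{|x|<1/2\}$ with $\kappa(0)>0$. Define $G=0$ for $t\leq0$, and
$$G(t,x):=\begin{cases}t^{-d}\kappa(x/t)\,(1,x/t),&0<t\leq\rho,\\ \rho^{-d}\kappa(x/\rho)\,e_0,&t>\rho.\end{cases}$$
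Then $\dv G=\delta_0$, so $J:=G*f$ satisfies the first part of (a). It vanishes on $\{\theta=0\}$, and its spatial part has length at most $J^0/2$. Only the bounded part of $G$ contributes on $\Omega^{8\delta}$, and there $J^0\geq G^0*\partial_t\theta>0$. This proves (c).

\textit{Step 2. Its cost.} Put $\nu:=\theta^{1-q}f^q$. Since $h'^2\leq Ch$ and $q\leq2$, we have $\theta^{1-q}|\nabla\theta|^q\leq C\ep$. Also $\theta=\ep$ on the support of $r$. Thus $\|\nu\|_{L^1}\leq C\ep$.

The function $\theta$ is nondecreasing along the directions in the support of $G$. Therefore $\theta^{1/q-1}|J|\leq|G|*\nu^{1/q}$. We have $|G|\leq C|X|^{-d}\mathbf 1_{B_{2\rho}}+C$. Fix $\beta\in(d-\frac1d,d)$. The exponent conjugate to $q$ is $d+1$, and $d-\beta/q<1$, so $|X|^{\beta/q-d}\in L^{d+1}(B_{2\rho})$. H\"older's inequality gives
\begin{equation}\label{cost}
\theta^{1-q}|J|^q\leq C\,\big(|X|^{-\beta}\mathbf 1_{B_{2\rho}}\big)*\nu+C\ep .
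\end{equation}

\textit{Step 3. Paying for it.} Let $0\leq\zeta\in C_c^\infty(B_{3\rho})$ equal $1$ on $B_{2\rho}$, and set $\lambda_j(X)=\zeta(X)\dist(X,\R\ell_j)^{-\beta}$. Then $\lambda_j\geq|X|^{-\beta}$ on $B_{2\rho}$. Because $\beta<d$, both $\lambda_j$ and
$$\partial_{\ell_j}\lambda_j=(\partial_{\ell_j}\zeta)\dist(X,\R\ell_j)^{-\beta}$$
are integrable. So $\Sigma_2:=C\sum_j(\lambda_j*\nu)\,\ell_j\otimes\ell_j$ satisfies $\|\dv\Sigma_2\|\leq C\ep$.

Finally, suppose that the spatial part of a vector $J'$ has length at most $J'^0/2$. The state with entropy current $J'$ has $T\leq C_0|J'|^qT_*$, with $C_0$ depending only on $d$. By \eqref{add}, $(C_0|J'|^qT_*,J')\in\cC$. We apply this to $J'=J/\theta$. Together with \eqref{cost} and \eqref{add}, it gives (b).
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Choose $\ep$ small, and then $\sigma$ as in Lemmas \ref{lemma:T} and \ref{lemma:S}. Let $\Sigma_3$ be given by Lemma \ref{lemma:force} for $F=-\dv(T^\sigma+\Sigma_1+\Sigma_2)$, which has $\|F\|\leq C\ep$. We declare
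$$T':=T^\sigma+\Sigma_1+\Sigma_2+\Sigma_3,\qquad S':=(1-\theta)S^\sigma+J .$$
This pair equals $z$ outside $\Omega^\delta$ and satisfies \eqref{weak}. On $\Omega^{8\delta}$ it equals $(T*k_\sigma+\Sigma_3,\ (1-\ep)S*k_\sigma+J)$, so it has the stated properties there.

It remains to check the reserve. On $\Omega^\delta$ the function $\omega=\omega(t-\varphi)$ is uniformly continuous and bounded below. So, for $\sigma$ small, we can write there
$$z^\sigma=(T^\flat,S^\sigma)+((1-\ep)\omega T_*,0),$$
with $(T^\flat,S^\sigma)$ $\cC$-valued. Then
\begin{align*}
z'-\big(((1-\ep)\omega-2C\ep)T_*,\,0\big)
&=\Big[(1-\theta)(T^\flat,S^\sigma)+(\Sigma_2+C\ep T_*,J)\Big]\\
&\quad+\big(\theta T^\flat+\Sigma_1+\Sigma_3+C\ep T_*,\ 0\big).
\end{align*}
The bracket is $\cC$-valued, by Lemma \ref{lemma:S}(b) and convexity. The last term is $\cD\times\{0\}$-valued. By \eqref{add}, $z'$ is a subsolution with reserve $(1-\ep_0)\omega$ once $\ep$ is small enough.
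\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Start from the subsolution of Theorem \ref{thm:reserve}. Apply Proposition \ref{prop:step} repeatedly, with $\delta_n\downarrow0$ and tolerances $\ep_{0,n}\leq2^{-n}$, to get subsolutions $z_n$. Let $Z_n\subset\Omega^{8\delta_n}$ be increasing compact sets which exhaust $\Mix$.

On a neighbourhood of $Z_n$, $z_n$ is continuous and $S_n$ is timelike. Hence $\sup_{Z_n}|z_{n+1}-z_n|$ is as small as we wish if $\ep_{0,n+1}$ is small. We make it less than $2^{-n-1}\min_{m\leq n}d_m$, where $d_m\in(0,1]$ is a lower bound for the distance from $S_m(Z_m)$ to the null cone.

Then $z_n$ converges locally uniformly in $\Mix$ to a continuous pair with $S$ timelike. A subsequence also converges weakly to an element of $\Sub(U^\circ)$, which has reserve $\omega\prod_n(1-\ep_{0,n})$.
\end{proof}

\section{Proof of the main results and generalizations}\label{sec:proof}

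\subsection{Proof of Theorems \ref{thm:1} and \ref{thm:2}}

If $\Mix$ is empty, the subsolution given by Proposition \ref{prop:exist} is exact by Proposition \ref{prop:outside}. It is therefore an entropy solution with light-like singular part.

Otherwise, we apply the h-principle (Theorem \ref{thm:hp}) with $\Omega=\Mix$ to the subsolution of Theorem \ref{thm:reg}. The resulting subsolutions are $K$-valued in $\Mix$, and exact outside $\Mix$ by Proposition \ref{prop:outside}. This proves Theorem \ref{thm:1} and Theorem \ref{thm:2}(ii).

For Theorem \ref{thm:2}(i), let $z_1$ and $z_2$ be two entropy solutions. Their average is a subsolution, so it is exact outside $\Mix$. Consider the absolutely continuous parts at a.e.\ point there. If the average is light-like, then $S_1+S_2=0$, and so $S_1=S_2=0$. Otherwise the average equals $z_b$ for some $b$, and $\cH_b^0(z_1)+\cH_b^0(z_2)=0$. Lemma \ref{lemma:H} gives $z_1=z_2=z_b$. \qed

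\subsection{The whole space}

The size of the torus plays no role above. Finite speed of propagation then gives the following.

\begin{cor}
Every compactly supported finite $\Gamma$-valued measure on $\R^d$, $d\geq2$, is the initial datum of a global entropy solution on $(0,\infty)\times\R^d$ whose singular part is light-like.
\end{cor}
\begin{proof}
Let the datum be supported in $\{|x|\leq R\}$, and apply Theorem \ref{thm:1} on a torus of side $4(R+2)$. The energy equation and $|m|\leq E$ show that the solution vanishes for $|x|>R+t$. So it is a solution on $\R^d$ for $t<2$. For a.e.\ $a\in(1,2)$ it satisfies \eqref{weak} on $(0,a)$ with final values $U_a$ and $\eta(U_a)$. We restart from $U_a$ on a larger torus and repeat.
\end{proof}

\begin{rem}
Two features of \eqref{Euler} were essential. The fluxes are bounded by the energy, so weak limits satisfy the local balance laws. The trace of $T$ does not determine the pressure, so we could lower it in Lemma \ref{lemma:hull}. The first fails for the non-relativistic Euler equations, and the second for other barotropic equations of state. We make no claim in those cases.
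\end{rem}

\end{document}
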